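# POLYGON SPACES IN THE 3-SPHERE: A SPECTRAL GAP FOR BRAID AND MAPPING CLASS GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the action of the braid group on the moduli spaces of polygons in $S^3$ and, more generally, that of the mapping class group of a surface on its moduli space of flat $SU(2)$ connections. We show that this action has a spectral gap, whether or not the moduli space is singular, and that every infinite normal subgroup acts ergodically. Both proofs start from the fact that a Dehn twist bends a polygon through an angle determined by the length of a diagonal.

## 1. Introduction

Let $M$ be the space of closed geodesic polygons in $S^3$ with prescribed side lengths, taken up to rotation. Since $S^3=SU(2)$, this is also a moduli space of flat connections on a sphere with holes, and in that form it is defined for every compact oriented surface. It carries a symplectic form of finite volume, a bending flow for each simple closed curve, and an action of the mapping class group $\Gamma$ of the surface.

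Hausmann and Knutson propose these spaces for study in [HK, (7.5)]. The obstacle they point to is that the edges are now permuted by a braid group, which does not respect the complex structure. Goldman [Go2] proved that the action of $\Gamma$ is in fact ergodic. Our purpose is to show that it is ergodic in two much stronger senses.

Our main results hold in every genus and for all side lengths in $(0,\pi)$:

1. The action of $\Gamma$, and of each subgroup of finite index, has a spectral gap (Theorem (6.1)): there are no almost invariant vectors in $L^2(M)$ orthogonal to the constants. This includes the singular moduli spaces of closed surfaces.

2. Consequently, random walks on $\Gamma$ mix $M$ exponentially fast, and the symplectic volume is the only invariant mean on $L^\infty(M)$. Almost every orbit becomes $\varepsilon$-dense after $O(\log 1/\varepsilon)$ steps (Corollary (6.2)).

3. Every infinite normal subgroup of $\Gamma$ acts ergodically (Theorem (3.3)). This applies, for instance, to all terms of the Johnson filtration.

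Goldman's theorem was reproved with bending flows in [GX] and extended to other compact groups in [PX]. Ergodicity was obtained for the first Johnson subgroup by Funar and Marché [FM] and for the Torelli group by Bouilly [Bo]. For an arbitrary nontrivial normal subgroup and a closed surface, Marché and Wolff [MW] proved the weaker statement that almost every orbit is dense.

When $M$ is smooth of dimension 2, a spectral gap can be deduced from the expansion results of Cantat, Dupont and Martin-Baillon [CDM] and the work of DeWitt and Dolgopyat [DD]. We know of no earlier proof in higher dimension or in the presence of singularities.

Several of our tools are borrowed. Obtaining a gap from the absence of invariant measures on a projective space goes back to Furstenberg's lemma [Fu]; see [BG] for tori and [DD] for diffeomorphisms. Cantat and Dujardin [CD] use twist maps to rule out invariant directions. The compactification of §5 imitates that of Morgan and Shalen [MS].

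Section 2 fixes notation and states the results we quote. Section 3 treats normal subgroups. A sequence of almost invariant functions must either oscillate faster and faster or concentrate at the singularities. Sections 4 and 5 exclude these two possibilities, and Section 6 draws the conclusion. Section 7 contains remarks and open problems.

## 2. The polygon spaces in $S^3$

**(2.1)** We regard $SU(2)$ as the sphere of unit quaternions. Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $n$ boundary circles, where $3g-3+n\ge1$. Its fundamental group is
$$\Pi=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n\mid [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n=1\rangle .$$
Fix $\alpha\in(0,\pi)^n$. Let $M$ be the compact space of conjugacy classes of homomorphisms $\rho:\Pi\to SU(2)$ such that $\rho(c_j)$ lies at spherical distance $\alpha_j$ from $1$. When $g=0$, the points $1,\rho(c_1),\rho(c_1c_2),\dots$ are the vertices of a polygon with side lengths $\alpha$.

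A representation is reducible exactly when its image is abelian. For a polygon, this means that it is *lined*, that is, contained in a great circle. The irreducible classes form an open subset $M^*\subset M$, which we assume to be nonempty. It is a real analytic symplectic manifold of dimension $6g-6+2n$ and of finite volume. We normalize the volume to be $1$ and write $L^2=L^2(M^*)$.

**(2.2)** Let $\Gamma$ be the pure mapping class group of the interior of $\Sigma$. For $g=0$ it is the pure braid group of the sphere modulo its centre. By a *curve* we mean the isotopy class of an essential, non-peripheral simple closed curve. The group $\Gamma$ is finitely generated, and is generated by the Dehn twists $\tau_\gamma$ about curves. For such facts on surfaces we refer to [FaM].

Elements of $\Gamma$ act on $M$ by precomposition and preserve the symplectic form of $M^*$. By [Go2], *every $\Gamma$-invariant function in $L^2$ is constant.*

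**(2.3)** *Bending.* For a curve $\gamma$, let $\theta_\gamma(\rho)\in[0,\pi]$ be the distance from $1$ to $\rho(\gamma)$, and let $f_\gamma=2\cos\theta_\gamma$ be the trace. For a polygon, $\theta_\gamma$ is the length of a diagonal.

On the open set $M_\gamma\subset M^*$ where $0<\theta_\gamma<\pi$, write $\rho(\gamma)=\exp(\theta_\gamma\xi)$ with $\xi$ a unit imaginary quaternion. Cutting $\Sigma$ along $\gamma$ and regluing the connection by $\exp(t\xi)$ defines a smooth circle action $\phi_\gamma^t$ on $M_\gamma$, with $t\in\mathbf R/2\pi\mathbf Z$ ([Go1], [JW]; see [Tr] for polygons). Its generator $X_\gamma$ is the Hamiltonian vector field of a nonzero constant multiple of $\theta_\gamma$. It preserves $f_\delta$ whenever $\delta$ is disjoint from $\gamma$ or equal to it. With suitable orientation conventions,
$$\tau_\gamma^k(\rho)=\phi_\gamma^{\,k\theta_\gamma(\rho)}(\rho)\qquad(\rho\in M_\gamma,\ k\in\mathbf Z).$$

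**(2.4)** *Traces.* We quote two facts.

a) The traces of simple closed curves generate the ring of regular functions on the character variety. Hence the differentials $df_\gamma$ span the cotangent space at every point of $M^*$ [GX].

b) The $SL_2(\mathbf C)$-character variety with boundary traces $2\cos\alpha_j$ is reduced and irreducible of dimension $6g-6+2n$ ([RBC] for $n=0$, [Wh] for $n>0$). The trace functions of multicurves form a basis of its coordinate ring ([CM], [Wh]).

By b), a regular function or differential form which vanishes on a subset of $M^*$ of positive volume vanishes identically. Moreover, the functions $f_\gamma$ are non-constant and pairwise distinct on $M^*$. In particular $M_\gamma$ has full volume.

## 3. Twists in two directions and normal subgroups

**(3.1) Lemma.** *If $\gamma\ne\delta$ are curves, then $df_\gamma\wedge df_\delta\neq0$ almost everywhere.*

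*Proof.* There is a curve $\eta$ which is disjoint from $\gamma$, or equal to it, and which crosses $\delta$. Indeed, take $\eta=\gamma$ if $\gamma$ crosses $\delta$. Otherwise choose $\eta$ in the component of $\Sigma\setminus\gamma$ that contains $\delta$.

If the lemma fails, then $df_\gamma\wedge df_\delta=0$ everywhere, by (2.4). Thus $df_\delta$ is a multiple of $df_\gamma$ on a dense set. Since $df_\gamma(X_\eta)=0$, we get $df_\delta(X_\eta)=0$. By (2.3), $f_\delta$ is then invariant under $\tau_\eta$. So the distinct curves $\delta$ and $\tau_\eta\delta$ have the same trace function, contradicting (2.4). ∎

Let $U_\gamma f=f\circ\tau_\gamma$. The circle action $\phi_\gamma$ splits $L^2$ into weight spaces $H^\gamma_m$, $m\in\mathbf Z$. By (2.3), $U_\gamma$ acts on $H_m^\gamma$ as multiplication by $e^{im\theta_\gamma}$. Let $E_\gamma$ be the orthogonal projection onto $H_0^\gamma$.

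**(3.2) Proposition.** *If $\gamma\neq\delta$, then for all $f,h\in L^2$,*
$$\lim_{k\to\infty}\langle U_\gamma^kf,\,U_\delta^kh\rangle=\langle E_\gamma f,\,E_\delta h\rangle .$$

*Proof.* By linearity and density, we may assume $f\in H^\gamma_m$ and $h\in H^\delta_{m'}$. The inner product on the left is then
$$\int f\,\bar h\;e^{ik(m\theta_\gamma-m'\theta_\delta)} .$$
If $m=m'=0$ there is nothing to prove. Otherwise, by (3.1), the function $m\theta_\gamma-m'\theta_\delta$ is a submersion almost everywhere. It therefore pushes the measure $f\bar h\,d\mathrm{vol}$ forward to an absolutely continuous measure on $\mathbf R$. The integral tends to $0$ by the Riemann–Lebesgue lemma. ∎

**(3.3) Theorem.** *Every infinite normal subgroup $N$ of $\Gamma$ acts ergodically on $M^*$. So does every subgroup of finite index.*

*Proof.* Let $f\in L^2$ be $N$-invariant and let $\gamma$ be a curve.

Some element of $N$ moves $\gamma$. For otherwise $N$, being normal, would fix every curve of the orbit $\Gamma\gamma$. This orbit contains a pair of curves filling $\Sigma$, and the stabilizer of such a pair is finite.

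So let $\delta=\psi\gamma\neq\gamma$ with $\psi\in N$. Then $\tau_\delta=\psi\tau_\gamma\psi^{-1}$ and $\tau_\gamma$ have the same image in $\Gamma/N$. Hence $U_\gamma^kf=U_\delta^kf$ for all $k$, and (3.2) gives
$$\|f\|^2=\langle E_\gamma f,E_\delta f\rangle\le\|E_\gamma f\|\,\|f\| .$$
It follows that $f=E_\gamma f$, so $f$ is invariant under $\tau_\gamma$. As $\gamma$ was arbitrary, $f$ is $\Gamma$-invariant and therefore constant.

Finally, a subgroup of finite index contains an infinite normal subgroup. ∎

## 4. The action on tangent directions

We shall repeatedly use Poincaré's recurrence theorem in the following form. If a homeomorphism $T$ of a separable metric space preserves a finite Borel measure, then almost every point $x$ is *recurrent*: $T^{k_i}x\to x$ for some sequence $k_i\to\infty$.

Let $\mathbf P TM^*$ be the bundle of tangent lines of $M^*$.

**(4.1) Proposition.** *There is no $\Gamma$-invariant probability measure on $\mathbf PTM^*$.*

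*Proof.* Choose any Riemannian metric on $M^*$. Let $\gamma$ be a curve and $v\in T_\rho M^*$ a vector with $df_\gamma(v)\ne0$. The differential of the trace vanishes at $\pm1\in SU(2)$, so $\rho\in M_\gamma$ and $d\theta_\gamma(v)\ne0$. Differentiating the formula of (2.3) gives
$$D\tau_\gamma^k(v)=D\phi_\gamma^{\,k\theta_\gamma(\rho)}(v)+k\,d\theta_\gamma(v)\,X_\gamma(\tau_\gamma^k\rho).$$
The first term is bounded, because $\phi_\gamma$ is an action of a compact group. The field $X_\gamma$ does not vanish on the circle orbit of $\rho$, because $d\theta_\gamma\ne0$ at $\rho$. Hence $\|D\tau^k_\gamma(v)\|\to\infty$.

On the other hand, $df_\gamma(D\tau_\gamma^kv)=df_\gamma(v)$. So the continuous function $[u]\mapsto|df_\gamma(u)|/\|u\|$ is positive at $[v]$ and tends to $0$ along its orbit. Thus $[v]$ is not recurrent for $\tau_\gamma$.

There are only countably many curves. For an invariant probability measure, almost every line would therefore be annihilated by all the $df_\gamma$. By (2.4a), there is no such line. ∎

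## 5. Near the lined polygons

Readers interested only in smooth moduli spaces, where $M=M^*$, may go on to §6. Here we magnify the neighbourhood of a reducible representation. Outside the central representations, what appears in the limit is an action of $\Pi$ on the Euclidean plane.

**(5.1)** *A compactification.* Let $\Pi'=[\Pi,\Pi]$. Consider the nonzero functions $L:\Pi'\to[0,\infty)$ which are subadditive and invariant under inversion and under conjugation by $\Pi$. Let $r(L)$ be the maximum of $L$ on the commutators of the generators in (2.1).

Each $w\in\Pi'$ is a product of conjugates of these commutators and their inverses. Hence $L(w)\le C_w\,r(L)$, with $C_w$ independent of $L$. The set $\mathcal L$ of such functions, taken up to scale and with the topology of pointwise convergence, is therefore compact and metrizable. The group $\Gamma$ acts on it continuously.

An irreducible $\rho$ defines such a function, namely $L_\rho(w)=|\rho(w)-1|$. Let $\widehat M$ be the closure in $M\times\mathcal L$ of the graph of $\rho\mapsto[L_\rho]$. It is a compact $\Gamma$-space containing $M^*$ as an open subset. The complement $\partial\widehat M$ consists of pairs $(\chi,[L])$ with $\chi$ reducible.

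**(5.2)** The definition of recurrence gives the following test. Let an automorphism $\tau$ of $\Pi$ represent an element of $\Gamma$. Suppose that, for some $w_0,w\in\Pi'$,
$$L(\tau^kw_0)=L(w_0)>0\ \text{ for all }k,\qquad L(\tau^kw)\to\infty .$$
Then $(\chi,[L])$ is not recurrent for $\tau$.

For the rest of this section, $\nu$ is a finite $\Gamma$-invariant measure on $\partial\widehat M$. We shall prove that $\nu=0$. Given a point $(\chi,[L])$ of $\partial\widehat M$, we choose irreducible representations $\rho_j\to\chi$ such that $L_{\rho_j}/r_j\to L$, where $r_j=r(L_{\rho_j})\to0$.

**(5.3) Lemma.** *The points at which $\chi$ is central have measure $0$.*

*Proof.* Central representations occur only when $n=0$. After passing to a subsequence, the limit
$$e(w)=\lim\,(\rho_j(w)-1)/r_j$$
exists for all $w\in\Pi'$. The map $e$ is additive. It is also invariant under conjugation, because $\rho_j(x)\to\pm1$ for each $x\in\Pi$. Hence $\omega(x,y)=e([x,y])$ is a vector-valued alternating bilinear form on $H_1(\Sigma)$. It is nonzero, and it satisfies
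$$L([x,y])=|\omega(x,y)|,\qquad \sum_i\omega(a_i,b_i)=0 .$$

Let $\gamma$ be a primitive homology class, represented by a curve. Let $x,y$ be classes with intersection numbers $x\cdot\gamma=1$ and $y\cdot\gamma=0$. The twist $\tau_\gamma$ fixes $\gamma$ and $y$ in homology, and
$$\omega(\tau_\gamma^kx,y)=\omega(x,y)\pm k\,\omega(\gamma,y).$$
By (5.2), almost every point under consideration satisfies $\omega(\gamma,y)=0$ for all such $\gamma$ and $y$.

At such a point, the only pairs of basis vectors on which $\omega$ can be nonzero are the $(a_i,b_i)$. Taking $\gamma=a_i+a_j$ and $y=b_i-b_j$ shows that the values $\omega(a_i,b_i)$ are all equal. Their sum is $0$, so $\omega=0$, a contradiction. ∎

**(5.4)** *The limiting planar action.* Suppose now that $\chi$ is not central. We may take it with values in the unit circle of $\mathbf C\subset\mathbf H$. Choose $s\in\Pi$ with $\chi(s)\neq\pm1$, and conjugate the $\rho_j$ slightly so that $\rho_j(s)\in\mathbf C$. Write
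$$\rho_j(x)=z_j(x)+v_j(x)\,\mathbf j,\qquad z_j(x),\,v_j(x)\in\mathbf C .$$
Then $L_{\rho_j}([s,x])=2\,|\mathrm{Im}\,\rho_j(s)|\,|v_j(x)|$, and so $v_j(x)=O(r_j)$. Along a subsequence, the limit $u(x)=\chi(x)\lim v_j(x)/r_j$ exists for all $x$.

The multiplication rule for quaternions gives
$$u(xy)=u(x)+\chi(x)^2u(y),\qquad z_j(xy)=z_j(x)z_j(y)+O(r_j^2).$$
The first identity says that
$$x\cdot p=\chi(x)^2p+u(x)$$
is an action of $\Pi$ on $\mathbf C$ by orientation-preserving isometries. The second shows that $z_j(w)=1+O(r_j^2)$ for $w\in\Pi'$. So $L(w)=|u(w)|$ is the length of the translation by which $w$ acts. Since $L\ne0$, *the image of this action is not abelian.*

Put $\lambda_x=\chi(x)^2$. If $\lambda_x\ne1$, then $x$ acts as a rotation about a centre $p_x$. For two such elements,
$$L([x,y])=|1-\lambda_x|\,|1-\lambda_y|\,|p_x-p_y| .\tag{$*$}$$
Note that each boundary generator $c_j$ acts as a nontrivial rotation.

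**(5.5) Lemma.** *If $g\geq1$, then $\nu=0$.*

*Proof.* By (5.3), we need only consider points with $\chi$ non-central. Let $\gamma=[a_1,b_1]$. The twist about $\gamma$ conjugates $a_1$ and $b_1$ by $\gamma$ and fixes the other generators.

Suppose that $L(\gamma)>0$, so that $\gamma$ acts as a translation by some $t\neq0$. Then one of $a_1,b_1$, call it $a$, acts as a nontrivial rotation. So does one of the other generators, call it $x$: otherwise $n=0$, and $\gamma^{-1}$ would act as a product of commutators of translations. By $(*)$,
$$L(\tau_\gamma^k[a,x])=|1-\lambda_a|\,|1-\lambda_x|\,|p_a+kt-p_x|\longrightarrow\infty ,$$
while $\tau_\gamma$ fixes $\gamma$. By (5.2), we conclude that $L([a_1,b_1])=0$ almost everywhere.

Call $(a,b)$ a *handle* if $a$ and $b$ are based simple loops which cross at the base point and meet nowhere else. Up to order and inversion, all handles are images of $(a_1,b_1)$ under mapping classes. So, at almost every point, the two members of every handle act by commuting isometries.

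If $a$ belongs to a handle, then $\Pi$ is generated by $a$ together with the loops $b$ for which $(a,b)$ is a handle. To see this, take $a=a_1$, and use $b_1$ and its band sums with the other generators. In particular, the members of handles generate $\Pi$, so one of them, say $a$, acts nontrivially. The whole image of $\Pi$ then centralizes the isometry $a$.

But the centralizer of a nontrivial element in the group of orientation-preserving isometries of the plane is abelian. This contradicts (5.4). ∎

In genus $0$ there need not be any curve acting as a translation, and we use a pair of twists instead.

**(5.6) Lemma.** *Let $\beta_1,\dots,\beta_4\in(0,\pi)$ have sum $2\pi$, and put $\mu_i=e^{2i\beta_i}$, where the $i$ in front of $\beta_i$ is $\sqrt{-1}$. Then the matrices*
$$A=\begin{pmatrix}\mu_1\mu_2&0\\ 1-\mu_1&1\end{pmatrix},\qquad B=\begin{pmatrix}1&\mu_2(1-\mu_3)\\0&\mu_2\mu_3\end{pmatrix}$$
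*have no common invariant probability measure on $\mathbf CP^1$.*

*Proof.* A direct computation gives
$$\det(AB-BA)=\mu_2(1-\mu_1)(1-\mu_2)(1-\mu_3)(1-\mu_1\mu_2\mu_3).$$
Since $\mu_1\mu_2\mu_3\mu_4=1$, it follows that
$$\mathrm{tr}\,[A,B]=2-\frac{\det(AB-BA)}{\det A\,\det B}=2+\prod_{m=1}^4(1-\mu_m)=2+16\prod_{m=1}^4\sin\beta_m>2 .$$
By recurrence, an invariant measure is carried by the two fixed points of $[A,B]$. So $A$ and $B$ preserve a set of one or two points.

If they have a common fixed point, the trace of their commutator is $2$. Otherwise, in a suitable basis, one of $A,B,AB$ is diagonal and the other two are antidiagonal. If $d,d'$ are the eigenvalues of the diagonal one, those of $[A,B]$ are $d/d'$ and $d'/d$. Now $A$ and $B$ have eigenvalues of modulus $1$. So does $AB$, whose eigenvalues are $\mu_2$ and $\mu_1\mu_2\mu_3$. In either case $\mathrm{tr}\,[A,B]\le2$, a contradiction. ∎

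**(5.7) Lemma.** *Let $\beta_1,\dots,\beta_n\in(0,\pi)$ have sum $k\pi$, with $k$ an integer and $2\le k\le n-2$. Then they can be divided into four groups whose sums, reduced modulo $\pi$, lie in $(0,\pi)$ and add up to $2\pi$.*

*Proof.* We use induction on $n$, the case $n=4$ being trivial. Let $n\geq5$. The hypothesis is preserved if we merge two numbers of sum $<\pi$ when $k\le n-3$. It is also preserved if we merge two numbers of sum $>\pi$, and subtract $\pi$, when $k\ge3$.

If all pairs have sum $\geq\pi$, then $k\ge n/2>2$. If all pairs have sum $\leq\pi$, then $k\le n/2<n-2$. Hence one of the two moves is available, unless all pairs have sum exactly $\pi$. In that case every $\beta_j$ equals $\pi/2$ and $n$ is even, and we take groups of sizes $1,1,1,n-3$. ∎

**(5.8) Lemma.** *If $g=0$, then $\nu=0$.*

*Proof.* There are finitely many reducible classes, and each is fixed by $\Gamma$. So we may assume that $\nu$ lies over a single $\chi$. Write $\chi(c_j)=\epsilon_je^{i\beta_j}$, with $\epsilon_j=\pm1$ and $\beta_j\in(0,\pi)$. Then $\sum\beta_j=k\pi$ for an integer $k$ with $1\le k\le n-1$.

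Suppose that $k=1$. For any $\rho\in M$, the partial products of the elements $\epsilon_j\rho(c_j)$ form a broken geodesic of length $\pi$ from $1$ to $-1$. It must be an unbroken geodesic, so $\rho$ is reducible. This is contrary to $M^*\neq\emptyset$. The case $k=n-1$ is excluded in the same way, using the elements $-\epsilon_j\rho(c_j)$.

So (5.7) applies. After changing the generators by a braid, we may assume that the four groups consist of consecutive indices. Let $x_1,\dots,x_4$ be the corresponding products of the $c_j$, so that $x_1x_2x_3x_4=1$. In the planar action, $x_m$ is a rotation about a centre $p_m$, with a multiplier $\mu_m$ as in (5.6). Let $F=\langle x_1,x_2,x_3\rangle$.

*The four centres coincide almost everywhere.* The twist about $x_1x_2$ conjugates $x_1,x_2$ by $x_1x_2$ and fixes $x_3$. The twist about $x_2x_3$ conjugates $x_2,x_3$ by $x_2x_3$ and fixes $x_1$. They transform the column vector $(p_1-p_2,\ p_2-p_3)$ by the matrices $A$ and $B$ of (5.6).

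A point $[p_1-p_2:p_2-p_3]$ of $\mathbf CP^1$ determines the restriction of $L$ to $[F,F]$ up to scale. This correspondence is continuous and commutes with the two twists. It is at most two-to-one, because by $(*)$ the restriction determines the triangle $p_1p_2p_3$ up to similarity and reflection.

Suppose that $L|_{[F,F]}\ne0$ on a set of positive measure. We push the restriction of $\nu$ to this set forward by $[L]\mapsto[L|_{[F,F]}]$. We then lift it to $\mathbf CP^1$, giving equal weights to the points of each fibre. The result is invariant under $A$ and $B$, contrary to (5.6). Hence, almost everywhere, $x_1,\dots,x_4$ have a common centre $p$. By invariance of $\nu$, the four elements $\psi(x_m)$ also have a common centre, for every automorphism $\psi$ representing an element of $\Gamma$.

*All the generators fix $p$.* Let $c$ be a generator in the third or fourth group. The twist about the simple loop $x_2c$ fixes $x_1$ and conjugates $x_2$ by $x_2c$. So $x_2c$ fixes $p$, and therefore $c$ does. Using the relation $x_3x_4x_1x_2=1$, the same argument applies to the generators in the first two groups.

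The action thus consists of rotations about $p$, which contradicts (5.4). ∎

Lemmas (5.5) and (5.8) together give the following.

**(5.9) Proposition.** *Every $\Gamma$-invariant probability measure on $\widehat M$ is carried by $M^*$.* ∎

## 6. The spectral gap

Let $L^2_0\subset L^2$ be the subspace of functions of mean $0$.

**(6.1) Theorem.** *Let $\Lambda\subset\Gamma$ be a subgroup of finite index and let $S$ be a finite generating set of $\Lambda$. There is a constant $c>0$ such that*
$$\max_{\psi\in S}\|f\circ\psi-f\|\ \ge\ c\,\|f\|\qquad\text{for all } f\in L_0^2 .$$

*Proof.* Suppose not. Then there are unit vectors $f_j\in L^2_0$ such that $\|f_j\circ\psi-f_j\|\to0$ for every $\psi\in\Lambda$. Any weak limit of the $f_j$ is $\Lambda$-invariant and has mean $0$, so it vanishes by (3.3). Thus $f_j\to0$ weakly.

*No mass escapes to the singularities.* Passing to a subsequence, the probability measures $m_j=|f_j|^2\,d\mathrm{vol}$ converge weakly to a probability measure $m$ on the compact space $\widehat M$. For $\psi\in\Lambda$,
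$$\int\big|\,|f_j\circ\psi|^2-|f_j|^2\big|\le2\,\|f_j\circ\psi-f_j\|\longrightarrow0 ,$$
so $m$ is $\Lambda$-invariant. Its average over the finitely many cosets of $\Lambda$ is $\Gamma$-invariant. By (5.9), $m(M^*)=1$.

*The oscillations define an invariant measure.* We use Gérard's theorem on microlocal defect measures [Ge], which applies to any bounded sequence converging weakly to $0$. After passing to a further subsequence, there is a positive Radon measure $\sigma$ on the bundle of cotangent rays of $M^*$ such that
$$\langle Pf_j,f_j\rangle\longrightarrow\int\mathrm{symb}(P)\,d\sigma .$$
Here $P$ is any classical pseudodifferential operator of order $0$ with compactly supported kernel, and $\mathrm{symb}(P)$ is its principal symbol. Taking for $P$ the multiplication by a test function, we see that $\sigma$ projects to $m$. So $\sigma$ is a probability measure.

Let $\psi\in\Lambda$ and let $Uf=f\circ\psi$, a unitary operator. Then $U^{-1}PU$ is an operator of the same kind as $P$. Its principal symbol is that of $P$, transported by the cotangent lift of $\psi$. Moreover,
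$$\langle U^{-1}PUf_j,f_j\rangle-\langle Pf_j,f_j\rangle=\langle PUf_j,Uf_j\rangle-\langle Pf_j,f_j\rangle\longrightarrow0 .$$
Every compactly supported smooth function on the bundle of rays is a principal symbol. Hence $\sigma$ is $\Lambda$-invariant.

The symplectic form identifies cotangent vectors with tangent vectors, $\Gamma$-equivariantly. So $\sigma$ yields a $\Lambda$-invariant probability measure on $\mathbf PTM^*$. Averaging it over the cosets of $\Lambda$ contradicts (4.1). ∎

**(6.2) Corollary.** *Let $S$ be as above, with $1\in S$, and put $Qf=|S|^{-1}\sum_{\psi\in S}f\circ\psi$.*

a) *There is a number $\kappa<1$ such that $\|Q^kf-\int f\|\le\kappa^k\|f\|$ for all $f\in L^2$ and $k\geq 1$.*

b) *Integration against the symplectic volume is the only $\Lambda$-invariant mean on $L^\infty(M^*)$.*

c) *Fix a Riemannian metric on $M^*$ and a compact set $K\subset M^*$. There is a constant $C$ with the following property. For almost every $\rho$ and all sufficiently small $\varepsilon$, each point of $K$ lies within distance $\varepsilon$ of the image of $\rho$ under a word in $S$ of length at most $C\log(1/\varepsilon)$.*

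*Proof.* If unit vectors $f_j\in L^2_0$ satisfy $\|Qf_j\|\to1$, then $\|f_j\circ\psi-f_j\|\to0$ for all $\psi\in S$, by uniform convexity. So a) follows from (6.1). Part b) is equivalent to the spectral gap by the theorem of Rosenblatt and Schmidt ([Ro], [Sc]).

For c), let $d=\dim M^*$. Cover $K$ by $O(2^{jd})$ balls $D$ of radius $2^{-j}$, each of volume at least a constant times $2^{-jd}$. Apply a) to the indicator function of $D$. The set of $\rho$ which no word of length $k$ sends into $D$ then has volume at most $\kappa^{2k}/\mathrm{vol}(D)$. Take for $k$ a sufficiently large fixed multiple of $j$, sum over the balls, and apply the Borel–Cantelli lemma. ∎

## 7. Remarks and open problems

**(7.1)** The observation in [HK] that the braid action is not complex holds in a strong form: no measurable almost complex structure $J$ on $M^*$ is invariant under even one twist $\tau_\gamma$. Suppose that one were. By Lusin's theorem, $J$ is continuous on some compact set of positive volume in $M_\gamma$ on which $d\theta_\gamma\neq0$. Some point returns to this set infinitely often. Along a subsequence of the return times, the maps $k^{-1}D\tau_\gamma^k$ converge to a map of real rank $1$, by the formula in (4.1). This limit would be complex linear, which is impossible.

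**(7.2)** When $g=0$ and the side lengths are generic and small, $M$ is symplectomorphic to the space of Euclidean polygons with the same side lengths [Je]. So, for $n\geq4$, each nonempty generic space of $n$-gons in $\mathbf R^3$ studied in [HK] carries a symplectic action of the pure braid group with a spectral gap.

**(7.3)** The proof of (6.1), with $\Lambda=\Gamma$, also applies to the smooth moduli space with $g\geq2$, one boundary circle and boundary holonomy $-1$. It uses only (2.2), (2.3) and (2.4a), since there are no reducible points.

**(7.4)** We have treated only the group $SU(2)$. For other compact groups, our argument needs an analogue of (2.4a) at every irreducible point, and a substitute for §5. Does the spectral gap persist?

**(7.5)** Our proof is by contradiction and gives no value for $c$. How does the best constant depend on $\alpha$, $g$ and $n$?

**(7.6)** Which infinite normal subgroups act with a spectral gap? Is the representation of $\Gamma$ on $L_0^2$ irreducible when $g=0$ and $\alpha$ is generic?

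## REFERENCES

[BG] B. Bekka & Y. Guivarc'h. *On the spectral theory of groups of affine transformations of compact nilmanifolds.* Ann. Sci. École Norm. Sup. **48** (2015).

[Bo] Y. Bouilly. *On the Torelli groups action on compact character varieties.* Preprint (2020).

[CD] S. Cantat & R. Dujardin. *Hyperbolicity for large automorphism groups of projective surfaces.* Preprint (2022).

[CDM] S. Cantat, C. Dupont & F. Martin-Baillon. *Dynamics on Markov surfaces: classification of stationary measures.* Preprint (2024).

[CM] L. Charles & J. Marché. *Multicurves and regular functions on the representation variety of a surface in SU(2).* Comment. Math. Helv. **87** (2012).

[DD] J. DeWitt & D. Dolgopyat. *Conservative coexpanding on average diffeomorphisms.* Preprint (2025).

[FaM] B. Farb & D. Margalit. *A primer on mapping class groups.* Princeton University Press (2012).

[FM] L. Funar & J. Marché. *The first Johnson subgroups act ergodically on $SU_2$-character varieties.* J. Differential Geom. **95** (2013).

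[Fu] H. Furstenberg. *Noncommuting random products.* Trans. AMS **108** (1963).

[Ge] P. Gérard. *Microlocal defect measures.* Comm. Partial Differential Equations **16** (1991).

[Go1] W. Goldman. *Invariant functions on Lie groups and Hamiltonian flows of surface group representations.* Invent. Math. **85** (1986).

[Go2] W. Goldman. *Ergodic theory on moduli spaces.* Ann. of Math. **146** (1997).

[GX] W. Goldman & E. Xia. *Ergodicity of mapping class group actions on SU(2)-character varieties.* In "Geometry, rigidity, and group actions", University of Chicago Press (2011).

[HK] J.-C. Hausmann & A. Knutson. *Polygon spaces and Grassmannians.* Enseign. Math. **43** (1997). Paragraph numbers refer to the arXiv version.

[Je] L. Jeffrey. *Extended moduli spaces of flat connections on Riemann surfaces.* Math. Ann. **298** (1994).

[JW] L. Jeffrey & J. Weitsman. *Bohr–Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula.* Comm. Math. Phys. **150** (1992).

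[MS] J. Morgan & P. Shalen. *Valuations, trees, and degenerations of hyperbolic structures, I.* Ann. of Math. **120** (1984).

[MW] J. Marché & M. Wolff. *Transitivity of normal subgroups of the mapping class groups on character varieties.* Preprint.

[PX] D. Pickrell & E. Xia. *Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces.* Comment. Math. Helv. **77** (2002).

[RBC] A. Rapinchuk, V. Benyash-Krivetz & V. Chernousov. *Representation varieties of the fundamental groups of compact orientable surfaces.* Israel J. Math. **93** (1996).

[Ro] J. Rosenblatt. *Uniqueness of invariant means for measure-preserving transformations.* Trans. AMS **265** (1981).

[Sc] K. Schmidt. *Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions.* Ergodic Theory Dynam. Systems **1** (1981).

[Tr] T. Treloar. *The symplectic geometry of polygons in the 3-sphere.* Canad. J. Math. **54** (2002).

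[Wh] J. P. Whang. *Global geometry on moduli of local systems for surfaces with boundary.* Compos. Math. **156** (2020).
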